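\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\CH}{\mathsf{CH}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\poly}{poly}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{The Optimal Order of Approximation and the\\
Existential Theory of $\C((t))$ in the Counting Hierarchy}
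\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximate polynomial satisfiability (APS) asks for Laurent series in $t$ at which given polynomials vanish modulo $t$. Agarwal, Hari, Pandey, and Shukla, and independently Balaji, Shirmohammadi, Tavenas, and Worrell, recently placed APS in the Counting Hierarchy ($\CH$). Their algorithms work with Puiseux series and do not determine how large the poles of a Laurent series solution must be.

We extend the $\CH$ bound over the rationals from APS to the whole existential theory of the valued field $\C((t))$, with $t$ as a constant. In particular, APS with a prescribed order of approximation is in $\CH$, and the optimal order is computable in $\mathsf{FP}^{\CH}$. The same bound holds for solving polynomial systems in $\C[[t]]$, or modulo $t^N$ with $N$ in binary. The main step shows that a single multivariate discriminant controls solvability in Laurent series as a parameter moves. We derive this from McLean's theorem on contact invariants of hypersurface singularities.
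\end{abstract}

\section{Introduction}

Hilbert's Nullstellensatz ($\mathsf{HN}$) is the problem of deciding whether rational polynomials have a common complex zero. Andrews, Garg, and Schost showed that it lies in $\CH$~\cite{AGS26}. Its approximative version, APS, is due to Guo, Saxena, and Sinhababu~\cite{GSS19}. Write $K=\C((t))$ and $\OO=\C[[t]]$, and let $\val$ be the $t$-adic valuation. An \emph{approximate solution} of $F=(f_1,\ldots,f_m)\in\Q[x_1,\ldots,x_n]^m$ is a point $x\in K^n$ with $\val f_j(x)>0$ for all $j$. APS asks whether one exists, or equivalently whether $0\in\overline{F(\C^n)}$. The $\mathsf{PSPACE}$ bound of~\cite{GSS19} was lowered to $\CH$ in~\cite[Theorem~1.3]{AHPS26} and in~\cite{BSTW26}.

In border complexity, the cost of an approximation matters as well as its existence. Define the \emph{order} of $x\in K^n$ as the least integer $h\geq0$ with $\val x_i\geq-h$ for all $i$. This quantity controls the loss when interpolation turns an approximate algorithm into an exact one~\cite{Bin80}. The general upper bounds for it are exponential~\cite{LL89,GSS19}.

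\begin{problem}[APS of prescribed order]\label{prob:order}
Given arithmetic circuits for $F$ and an integer $h$ in binary, decide whether $F$ has an approximate solution of order at most $h$.
\end{problem}

The answer depends on the exponents of $t$ being integers. For example, the least order for $F=(x,\ x^ay^b-1)$ is $a/\gcd(a,b)$. Among Puiseux series the question disappears, since substituting $t^{1/e}$ for $t$ makes every pole arbitrarily small. We must therefore work in $K$ itself, which is not algebraically closed. Both APS and Problem~\ref{prob:order} are instances of the following problem.

\begin{problem}[Existential theory of $\C((t))$]\label{prob:ex}
The input is a Boolean formula $\Phi(x)$ whose atoms have the form $f=0$ or $\val f\geq\val f'$, with $f,f'\in\Q[t,x_1,\ldots,x_n]$ given by arithmetic circuits. Decide whether $\Phi(x)$ holds for some $x\in K^n$.
\end{problem}

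\subsection{Our Contributions}

\begin{theorem}\label{thm:main}
The existential theory of $\C((t))$ belongs to the Counting Hierarchy.
\end{theorem}

Circuits are division-free and have binary rational constants. Taking $\Phi=\bigwedge_j(\val f_j\geq\val t)$ recovers $\mathsf{APS}\in\CH$ over $\Q$.

\begin{corollary}\label{cor:main}
The following hold, with $h$, $r$ and $N$ given in binary.
\begin{enumerate}
\item \textbf{Order of approximation.} APS of prescribed order is in $\CH$. The least order of an approximate solution is computable in $\mathsf{FP}^{\CH}$.
\item \textbf{Order of degeneration.} Given the entries of a rational $3$-tensor $T$, one can decide in $\CH$ whether $t^hT$ is congruent modulo $t^{h+1}$ to a sum of $r$ simple tensors over $\C[t]$. The least such $h$ is computable in $\mathsf{FP}^{\CH}$.
\item \textbf{Jets and power series.} Solvability of a polynomial system over $\Q[t]$ in $\C[t]/(t^N)$, in $\C[[t]]$, or in $\C((t))$ is decidable in $\CH$.
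\end{enumerate}
\end{corollary}

\begin{remark}[Coefficient fields]
Number fields are covered: add a variable satisfying the minimal polynomial of a generator. The choice of root does not matter, because automorphisms of $\C$ act on $K$. Unlike the proof in~\cite{AHPS26}, ours does not apply in positive characteristic.
\end{remark}

\begin{remark}[Quantifier alternation]
Theorem~\ref{thm:main} does not extend to $\exists\forall$ sentences unless $\mathsf{NEXP}\subseteq\CH$. Comparing valuations of monomials expresses linear inequalities over $\Z$, and the $\exists\forall$ fragment of Presburger arithmetic is $\mathsf{NEXP}$-hard~\cite{Haa14}.
\end{remark}

\subsection{Related work}

\paragraph{Upper bounds in the Counting Hierarchy.}
The bounds for $\mathsf{HN}$~\cite{AGS26}, for APS~\cite{AHPS26,BSTW26}, and for the existential theory of the reals~\cite{Mei26} are proved over algebraically closed or real closed fields. There, generic slices or critical points reduce the search to a finite set. Generic slices can lose every $K$-point: the curve $x^2=ty^2$ has only one. Treating each series coefficient as an unknown turns Problem~\ref{prob:order} into an instance of $\mathsf{HN}$ with exponentially many variables, solvable in exponential space. We have found no published polynomial-space bound for Problem~\ref{prob:order} or Problem~\ref{prob:ex}. Our last step, a test on a trailing coefficient, follows~\cite{AHPS26,BSTW26}.

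\paragraph{Equations over series.}
The theory of $\C((t))$ is decidable by work of Ax--Kochen and Ershov~\cite{AK66}. Greenberg reduced solvability in power series to solvability modulo a power of $t$~\cite{Gre66}. The explicit bound of Rond~\cite{Ron} is doubly exponential in the number of variables, which is too large for our purpose. Locating rational points by roots of derivatives is a classical device from cell decomposition~\cite{Coh69}. Recent bounds on the order of degeneration of special tensors appear in~\cite{GKO26}.

\paragraph{Singularities and Floer theory.}
McLean used Floer cohomology to show that certain resolution data of a hypersurface singularity are contact invariants of its link~\cite{McL19}. The relation of these data to arcs is developed in~\cite{BFLN22}. Fern\'andez de Bobadilla and Pe\l ka applied this circle of ideas to families, proving that constant Milnor number implies constant multiplicity~\cite{FP24}. Our deformation argument is in the same spirit. It uses McLean's theorem as a black box.

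\section{Proof Ideas}

\paragraph{1. One polynomial.}
First suppose that the pole order and the precision are both prescribed. A norm form combines all constraints into one condition $\val g(x)=0$.

\paragraph{2. One discriminant for each coordinate.}
We move the coordinates of a solution, from the last to the first, to positions with short descriptions. When $x_i$ moves, a suitable choice of $x_1,\ldots,x_{i-1}$ must continue to exist. Cell decomposition ensures this through $i-1$ nested eliminations, each of which would cost further levels of $\CH$. We show that it suffices to control the discriminant of $g$ with respect to $x_1,\ldots,x_{i-1}$ jointly.

\paragraph{3. Why the discriminant suffices.}
We regard $t$ as a complex coordinate and encode solutions as arcs through an isolated hypersurface singularity. While the valuation of the discriminant stays constant, the link of this singularity moves by a contact isotopy. McLean's theorem then shows that the required arcs persist.

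\paragraph{4. Recognizing Laurent series.}
This leaves exponentially many finite systems. Their solutions are Puiseux series. A fractional exponent below $\kappa$ produces a pole in the $\kappa$th derivative with respect to $t$, so one valuation test detects it.

\paragraph{5. Exact equations.}
The degrees of these systems in $x$ do not depend on the pole order or the precision. A covering-space argument then shows that exponential values of both suffice.

\section{Preliminaries}

\subsection{Series and discs}

The algebraic closure $\overline K$ is the field of Puiseux series. We write $\overline\OO$ for its valuation ring. For a nonzero polynomial $P$ over $\overline K$, the \emph{trailing coefficient} $\TC_tP$ is the coefficient of the least power of $t$. It is a polynomial over $\C$, and it is multiplicative in $P$.

\begin{lemma}\label{lem:disc}
Let $0\neq Q\in K[y]$, $c\in K$ and $\rho\in\Q$. Suppose that the disc $\{y\in\overline K:\val(y-c)\geq\rho\}$ contains exactly $l+1\geq1$ roots of $Q$, counted with multiplicity. Then it contains a root of $Q^{(l)}$ that lies in $K$.
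\end{lemma}

\begin{proof}
The polynomial $\TC_tQ(c+t^\rho Y)$ has degree $l+1$, so its $l$th derivative has degree one. Hence $Q^{(l)}$ has exactly one root in the disc. The Galois group of $\overline K/K$ preserves the disc and $Q^{(l)}$, and therefore fixes this root.
\end{proof}

\subsection{Arcs and links}

Let $G$ be a polynomial on $\C^{k+1}$, $k\geq1$, whose zero set has an isolated singular point at $0$. Its \emph{link} is the intersection of $\{G=0\}$ with a small sphere around $0$. Complex tangencies make the sphere a contact manifold and the link a contact submanifold. Two links are \emph{embedded contactomorphic} if a contactomorphism of the spheres carries one to the other.

A log resolution of $G$ at $0$ is \emph{$M$-separating} if any two intersecting components of the total transform have multiplicities with sum greater than $M$. Such resolutions exist for every $M$~\cite[Section~2]{BFLN22}.

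\begin{theorem}[{McLean~\cite[Corollary~1.3]{McL19}}]\label{thm:mclean}
Take an $M$-separating resolution whose exceptional divisors have multiplicities $m_i$ and discrepancies $a_i$. Then
\[
\inf\{(a_i+1)M/m_i:\ m_i\text{ divides }M\}\in\Z\cup\{\infty\}
\]
is an invariant of the link up to embedded contactomorphism.
\end{theorem}

Say that $G$ \emph{attains order $M$} if $G(\gamma)$ has order exactly $M$ in $\sigma$ for some arc $\gamma\in(\sigma\C[[\sigma]])^{k+1}$.

\begin{corollary}\label{cor:arcs}
Polynomials with embedded contactomorphic links attain the same orders.
\end{corollary}

\begin{proof}
An arc of order $M$ lifts to an $M$-separating resolution. The lift meets an exceptional divisor and no other component of the total transform. The multiplicity $m_i$ of this divisor thus divides $M$. Conversely, if $m_i$ divides $M$, an arc meeting that divisor to order $M/m_i$ at a general point gives order $M$. So $G$ attains order $M$ exactly when the infimum in Theorem~\ref{thm:mclean} is finite.
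\end{proof}

\subsection{Complexity theoretic inputs}

Let $L$ be the input length. We consider families of rational Laurent polynomials in $\poly(L)$ variables, indexed by the input and by further strings of length $\poly(L)$. Each member is written as an integer Laurent polynomial divided by a positive integer. The family is \emph{explicit} if all exponents and bit lengths are at most $2^{\poly(L)}$ in absolute value, and any specified sign or bit can be computed in $\CH$.

Polynomials given by circuits are explicit. Sums and products of $2^{\poly(L)}$ members of an explicit family again form explicit families. These standard facts follow by Kronecker substitution from the uniform threshold circuits for iterated integer arithmetic~\cite{HAB02}; see~\cite{Bur09,KP11}. Explicitness is therefore also preserved by coefficient extraction, substitution, and derivatives of exponential order. Each operation costs a constant number of levels of $\CH$, so we may nest only a constant number of them.

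Let $R$ be a ring of polynomials over $\Q$ in which some variables are inverted. Call a system $E_1,\ldots,E_k\in R[x_1,\ldots,x_k]$ \emph{monic} if the leading term of each $E_i$ is a unit of $R$ times $x_i^{e_i}$, with $e_i\geq1$. Here we use the graded lexicographic order with $x_1>\cdots>x_k$. Such a system is a Gr\"obner basis. Hence $R[x]/(E)$ is free of rank $B=\prod e_i$, with a monomial basis.

Write $\Tr_E(F)$ and $\Nm_E(F)$ for the trace and determinant of multiplication by $F$ on this module. Both commute with specialization of $R$. Over an algebraically closed field they are the sum and the product of the values of $F$ at the solutions of $E$, counted with multiplicity. The next lemma is a form of the resultant computation of~\cite{AGS26}. We include a direct proof for monic systems.

\begin{lemma}\label{lem:norm}
If the monic system $E$ and the polynomial $F$ are explicit, then so are $\Tr_E(F)$ and $\Nm_E(F)$.
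\end{lemma}

\begin{proof}
Normalize $E_i=x_i^{e_i}-R_i$, and let $J$ be the Jacobian determinant of $E$. The trace of $F$ is the global residue of $FJ$. By the expansion formula for global residues~\cite{CDS96}, it is the coefficient of $(x_1\cdots x_k)^{-1}$ in
\[
FJ\prod_{i=1}^k\ \sum_{l\geq0}R_i^{\,l}\,x_i^{-e_i(l+1)}.
\]
Give $x_i$ the weight $c^k+c^{k-i}$, where $c=1+\max e_i$. Every monomial of $R_ix_i^{-e_i}$ has negative weight, so only terms with $l\leq2^{\poly(L)}$ contribute. Thus the traces $\Tr_E(F^j)$, $j\leq B$, form an explicit family. By Newton's identities, $(-1)^B\Nm_E(F)$ is the coefficient of $Z^B$ in
\[
\sum_{l=0}^B\frac1{l!}\Bigl(-\sum_{j=1}^B\Tr_E(F^j)\frac{Z^j}{j}\Bigr)^l.\qedhere
\]
\end{proof}

\section{The geometry of Laurent series solutions}\label{sec:geometry}

Fix $f_1,\ldots,f_m\in\Z[t,x_1,\ldots,x_n]$ of degree at most $d$ in $x$. For integers $h,N\geq0$, put
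\[
\Sol(h,N)=\{x\in K^n:\ \val x_i\geq-h\text{ and }\val f_j(t,x)\geq N\text{ for all }i,j\}.
\]
With $\varphi_j=t^{-N}f_j(t,t^{-h}x)$, this set is a rescaling of
\[
S=\{x\in\OO^n:\ \varphi_j(x)\in\OO\text{ for all }j\}.
\]
Let $\kappa=N+hd+1$. Then $t^\kappa\varphi_j\in\Z[t,x]$, so $S$ is invariant under translation by $t^\kappa\OO^n$.

\subsection{One polynomial and its discriminants}

Set $s=m+n+1$ and $\delta=s(d+1)$, and define
\begin{equation}\label{eq:g}
g=1+\sum_{j=1}^m t^j\varphi_j^{\,s}+\sum_{i=1}^n t^{m+i}x_i^\delta .
\end{equation}
At a point of $K^n$, the nonzero summands have valuations that are distinct modulo $s$. So $\val g$ is the least of these valuations, and
\begin{equation}\label{eq:S}
S=\{x\in K^n:\ \val g(x)=0\}.
\end{equation}

Write $\partial_i=\partial/\partial x_i$. For $0\leq k<n$, the system $\partial_1g,\ldots,\partial_kg$ is monic in $x_1,\ldots,x_k$. Define the discriminant
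\[
P_k=\Nm_{\partial_1g,\ldots,\partial_kg}(g)\in\Q[t^{\pm1}][x_{k+1},\ldots,x_n],
\]
so that $P_0=g$. Each $P_k$ is obtained directly from $g$, without using the others.

\begin{lemma}\label{lem:P}
The polynomial $P_k$ lies in the ideal $(g,\partial_1g,\ldots,\partial_kg)$ of $\Q[t^{\pm1}][x]$. Its part of highest total degree in $x$ is $\bigl(\sum_{i>k}t^{m+i}x_i^\delta\bigr)^{(\delta-1)^k}$.
\end{lemma}

\begin{proof}
The first claim follows from the Cayley--Hamilton theorem. For the second, homogenize $g$ with a variable $x_0$. The quotient algebra is then graded and free of rank $(\delta-1)^k$, so the norm is homogeneous of degree $\delta(\delta-1)^k$. At $x_0=0$ the relations become $x_i^{\delta-1}=0$ for $i\leq k$, and $g$ acts as the scalar $\sum_{i>k}t^{m+i}x_i^\delta$.
\end{proof}

\subsection{Moving a parameter}

We first give a criterion for a family of links to be constant. Below, $y=(y_1,\ldots,y_k)$ with $k\geq1$, and $|y|$ is the Euclidean norm.

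\begin{lemma}\label{lem:contact}
Let $G_u(t,y)$ be polynomial in $u,t,y$, where $u$ runs along a smooth path in $\C$ from $0$ to $1$. Suppose that each $G_u$ is singular at the origin and that $G_u(0,y)=\sum_i y_i^D$. Suppose also that for some $\eta>0$,
\begin{equation}\label{eq:smooth}
(G_u,\nabla_yG_u)\neq0\quad\text{whenever $u$ is on the path, }\ 0<|t|\leq\eta,\ |y|\leq1.
\end{equation}
Then $G_0$ and $G_1$ have isolated singularities at the origin, with embedded contactomorphic links.
\end{lemma}

\begin{proof}
Let $V_u=\{G_u=0\}\setminus\{0\}$. In the region $|t|\leq\eta$, $|y|\leq1$ we have $\nabla_yG_u\neq0$ on $V_u$, including at $t=0$. So $V_u$ is smooth there, and $t$ is a submersion on it.

The origin has a neighborhood $U$ with the following property for $u\in\{0,1\}$:
\begin{equation}\label{eq:forms}
\text{no form }a\,d|t|^2+b\,d|y|^2\text{ with }a,b>0\text{ vanishes on a tangent space of }V_u\cap U.
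\end{equation}
Indeed, the points of $V_u$ where some such form vanishes make up a semialgebraic set. If they accumulated at $0$, the curve selection lemma~\cite{Mil68} would give a real analytic arc of such points issuing from $0$. Near its start, $|t|^2$ and $|y|^2$ have nonnegative derivatives along the arc, and these are not both zero. This is a contradiction.

Choose $0<\varepsilon<1$ and decrease $\eta$ so that $\mathcal B=\{|t|\leq\eta,\ |y|\leq\varepsilon\}$ lies in $U$. The cone $\sum y_i^D=0$ is transverse to all spheres around $0$. By compactness, we may decrease $\eta$ so that every slice $\{y:G_u(t,y)=0\}$, with $u$ on the path and $|t|\leq\eta$, is transverse to the spheres with radii in $[\varepsilon/2,\varepsilon]$.

Take a smooth convex function $\chi$ that vanishes on $(-\infty,\varepsilon^2/4]$, has positive derivative elsewhere, and satisfies $\chi(\varepsilon^2)=1$. For $\lambda\geq0$ put
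\[
\rho_\lambda=|t|^2/\eta^2+\chi(|y|^2)+\lambda|y|^2.
\]
The sets $\{\rho_\lambda\leq1\}$ lie in $\mathcal B$. The hypersurface $\{\rho_0=1\}$ is transverse to every $V_u$. Where $|y|>\varepsilon/2$, this follows by restricting to the slice. Where $|y|\leq\varepsilon/2$, we have $|t|=\eta$ and $d\rho_0=d|t|^2/\eta^2$, and $t$ is a submersion on $V_u$. By compactness, $\Sigma=\{\rho_\lambda=1\}$ is still transverse to every $V_u$ for a small $\lambda>0$. This $\rho_\lambda$ has positive definite Hessian. Hence $\Sigma$ is a strictly pseudoconvex sphere, and the sets $V_u\cap\Sigma$ form a smooth family of contact submanifolds.

For $u\in\{0,1\}$, interpolate linearly between $\rho_\lambda$ and $(|t|^2+|y|^2)/\varepsilon_0^2$, with $\varepsilon_0$ small. Each interpolating function has positive definite Hessian. Its level set at $1$ lies in $\mathcal B$, and is transverse to $V_u$ by~\eqref{eq:forms}. The two links are thus joined by a family of pairs, each consisting of a contact sphere and a closed contact submanifold. Gray stability and the contact isotopy extension theorem~\cite[Theorems~2.2.2 and~2.6.12]{Gei08} give the required contactomorphism.
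\end{proof}

The next proposition is the main step of the paper.

\begin{proposition}[Persistence of solutions]\label{prop:move}
Let $k\geq0$, and let $H\in\C[t^{\pm1},u,x_1,\ldots,x_k]$ have the form
\[
H=\sum_{i=1}^k t^{m+i}x_i^\delta+(\text{terms of degree less than $\delta$ in }x).
\]
Suppose that the ideal $(H,\partial_1H,\ldots,\partial_kH)$ contains $p(u)+t\,p_1(t,u)$, where $p,p_1$ are polynomials and $p(0)p(1)\neq0$. If $\val H=0$ has a solution in $K^k$ for $u=0$, then it has one for $u=1$.
\end{proposition}

\begin{proof}
If $k=0$, then $\TC_tH$ divides $p$, so $H$ has the same valuation at $u=0$ and $u=1$. Assume $k\geq1$, and let $\xi$ be a solution for $u=0$.

\emph{Encoding by arcs.}
For a sufficiently large integer $\omega$, we have $t^\omega\xi\in(t\OO)^k$, $M_0:=\omega\delta-m>0$, and
\[
\widetilde H(t,u,y):=t^{M_0}H(t,u,t^{-\omega}y)=\sum_{i=1}^k t^iy_i^\delta+t^{\delta(k+1)}R,
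\qquad R\in\C[t,u,y].
\]
Put $A=M_0+1$ and $M=A+M_0$. For an integer $D>M$ to be chosen, let
\[
G_u(t,y)=\sum_{i=1}^k y_i^D+t^A\widetilde H(t,u,y).
\]
This polynomial is singular at the origin. Consider an arc $(t(\sigma),y(\sigma))$ through the origin. If $t(\sigma)$ has order at least two, or is zero, then $G_u$ has order at least $\min(D,2A)>M$ along it. Otherwise we may take $t$ as the parameter, and the order is $M$ exactly when $\val\widetilde H=M_0$. Hence $G_0$ attains order $M$. Moreover, if $G_1$ attains order $M$, then $\val H=0$ has a solution for $u=1$.

Choose a path from $0$ to $1$ that avoids the zeros of $p$. By Lemma~\ref{lem:contact} and Corollary~\ref{cor:arcs}, it remains to choose $D$ so that~\eqref{eq:smooth} holds.

\emph{Uniform smoothness.}
In the rest of this proof, $\partial_i=\partial/\partial y_i$. By hypothesis there is an integer $C$ such that $t^C(p+tp_1)$ lies in the ideal of $\C[t,u,y]$ generated by $\widetilde H$ and the $\partial_i\widetilde H$. Choose
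\[
D>\max\{M,\ A+C+1,\ \delta(A+k+1)\}.
\]
Suppose that~\eqref{eq:smooth} fails for every $\eta$. Then the closure of $\{G_u=0,\ \nabla_yG_u=0,\ t\neq0\}$ contains a point with $t=0$ and with $u$ on the path. Parametrize a branch of a curve in this set that tends to that point. This gives $u\in\overline\OO$ and $y\in\overline\OO^k$ with $\val p(u)=0$ and
\begin{equation}\label{eq:crit}
t^A\widetilde H=-\sum_i y_i^D,\qquad t^A\partial_i\widetilde H=-Dy_i^{D-1}\quad(1\leq i\leq k).
\end{equation}
Let $I=\{i:\val y_i<k+1\}$. If $I$ is empty, then~\eqref{eq:crit} shows that $\widetilde H$ and all $\partial_i\widetilde H$ have valuation at least $D-1-A>C$. This is impossible, since $t^C(p+tp_1)$ has valuation $C$.

So $I$ is nonempty. For $i\in I$, the form of $\widetilde H$ gives $\val\partial_i\widetilde H=i+(\delta-1)\val y_i$. By~\eqref{eq:crit},
\[
\val y_i=\frac{A+i}{D-\delta}\in(0,1/\delta).
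\]
Thus $\val(t^iy_i^\delta)$ lies in $(i,i+1)$ for $i\in I$, and it exceeds $k+1$ for $i\notin I$. The least of these valuations occurs only once, so $\val\sum_it^iy_i^\delta<k+1$. On the other hand,~\eqref{eq:crit} gives $D\widetilde H-\sum_iy_i\partial_i\widetilde H=0$, and hence
\[
(D-\delta)\sum_i t^iy_i^\delta\in t^{\delta(k+1)}\overline\OO .
\]
This contradiction proves~\eqref{eq:smooth}.
\end{proof}

The integers $\omega$ and $D$ occur only in this proof. Their size has no effect on the algorithm.

\subsection{Sample points}

Put $Q_i=x_iP_{i-1}$, a polynomial in $x_i,\ldots,x_n$ of total degree $q_i=\delta(\delta-1)^{i-1}+1$. A \emph{type} is a list of integers $(l_i,a_i,r_i)_{1\leq i\leq n}$ with
\[
0\leq l_i<q_i,\qquad 0\leq a_i\leq q_i,\qquad 0\leq r_i\leq\kappa.
\]
Its \emph{sample system} is
\begin{equation}\label{eq:E}
E_i=(\partial_i^{\,l_i}Q_i)(x_i-a_it^{r_i},x_{i+1},\ldots,x_n)\qquad(1\leq i\leq n).
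\end{equation}
By Lemma~\ref{lem:P}, this system is monic over $\Q[t^{\pm1}]$.

\begin{theorem}\label{thm:sample}
If $S$ is nonempty, then it contains a solution of the sample system of some type.
\end{theorem}

\begin{proof}
We use descending induction on $i$. Let $\xi\in S$ satisfy $E_{i+1}=\cdots=E_n=0$. We find a point of $S$ that has the same last coordinates $\xi_{>i}$ and also satisfies a suitable $E_i$.

Let $Q(y)=Q_i(y,\xi_{>i})\in K[y]$, which has degree $q_i$. Let $\rho$ be the maximum of $\val(\xi_i-\alpha)$ over the roots $\alpha$ of $Q$. After adding a general complex multiple of $t^\kappa$ to $\xi_i$, we have $\rho\leq\kappa$. Since $0$ is a root, $\rho\geq0$. Lemma~\ref{lem:disc} gives $l_i<q_i$ and a root $\beta\in K$ of $Q^{(l_i)}$ with $\val(\beta-\xi_i)\geq\rho$.

If $\rho\notin\Z$, then $\val(\beta-\xi_i)>\rho$, and we take $a_i=r_i=0$. If $\rho\in\Z$, take $r_i=\rho$ and choose $a_i\in\{0,\ldots,q_i\}$ such that $\val(\beta+a_it^\rho-\alpha)\leq\rho$ for every root $\alpha$. This is possible because each root excludes at most one value. In both cases $\xi_i'=\beta+a_it^{r_i}$ satisfies $E_i(\xi_i',\xi_{>i})=0$ and
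\[
\val(\xi_i'-\xi_i)\geq\rho,\qquad
\val(\xi_i'-\alpha)=\val(\xi_i-\alpha)\quad\text{for every root }\alpha.
\]

Put $c(u)=\xi_i+u(\xi_i'-\xi_i)$. For $u\in\C$ we have $\val(c(u)-\alpha)\geq\val(\xi_i-\alpha)$, with equality at $u=0$ and $u=1$. Multiplying over the roots of $P_{i-1}(y,\xi_{>i})$ gives
\begin{equation}\label{eq:lead}
P_{i-1}(c(u),\xi_{>i})\in t^\nu\bigl(p(u)+t\OO[u]\bigr)
\end{equation}
for some $\nu\in\Z$ and $p\in\C[u]$ with $p(0)p(1)\neq0$.

Truncate $\xi_i$, $\xi_i'$ and $\xi_{>i}$ to polynomials in $t$ at a sufficiently high precision. This affects neither~\eqref{eq:lead} nor membership in $S$. By Lemma~\ref{lem:P} and~\eqref{eq:S}, Proposition~\ref{prop:move} now applies to
\[
H=g(x_1,\ldots,x_{i-1},c(u),\xi_{>i}).
\]
It gives $x'\in K^{i-1}$ with $(x',\xi_i',\xi_{>i})\in S$. Undoing the truncation completes the induction step.
\end{proof}

\section{Effective construction in the Counting Hierarchy}

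\subsection{Recognizing Laurent series}

Call $z\in\overline K^n$ \emph{good} if $\val(\partial_t^\kappa z_i)\geq0$ and $\val\varphi_j(z)\geq0$ for all $i,j$.

\begin{lemma}\label{lem:good}
Every point of $S$ is good. If a good point exists, then $S$ is nonempty.
\end{lemma}

\begin{proof}
The first claim is immediate. For the second, use
\[
\partial_t^\kappa t^\theta=\theta(\theta-1)\cdots(\theta-\kappa+1)\,t^{\theta-\kappa}.
\]
If $z$ is good, every exponent below $\kappa$ in its coordinates must belong to $\{0,\ldots,\kappa-1\}$. Hence $z\equiv\tilde z$ modulo $t^\kappa\overline\OO$ for some $\tilde z\in\C[t]^n$. Then $\varphi_j(\tilde z)-\varphi_j(z)\in\overline\OO$, so $\tilde z\in S$.
\end{proof}

We cannot afford $\kappa$ successive implicit differentiations, so we use a closed formula. For $W\in\Q[t,y]$, put
\begin{gather*}
J=\partial_yW,\qquad \Psi=J\zeta-W(t+\eta,y+\zeta)+W(t,y),\\
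C_W=\sum_{k=1}^{2\kappa-1}\frac1k\,J^{2\kappa-1-k}\,[\eta^\kappa\zeta^{k-1}]\Psi^k\ \in\Q[t,y].
\end{gather*}
Here $\eta,\zeta$ are new variables, and brackets denote coefficient extraction.

\begin{lemma}\label{lem:lagrange}
If $z\in\overline K$ is a simple root of $W$, then $\partial_t^\kappa z/\kappa!=C_W(z)/J(z)^{2\kappa-1}$.
\end{lemma}

\begin{proof}
The series $\zeta(\eta)=\sum_{k\geq1}\partial_t^kz\,\eta^k/k!$ satisfies $W(t+\eta,z+\zeta)=0$. Equivalently, $\zeta=\Psi/J$ at $y=z$. Both $\Psi$ and $\partial_\zeta\Psi$ vanish at $\eta=\zeta=0$. The Lagrange formula for implicit functions~\cite{Sok09} therefore gives
\[
\zeta(\eta)=\sum_{k\geq1}\frac1k[\zeta^{k-1}](\Psi/J)^k.
\]
Every monomial $\eta^a\zeta^b$ of $\Psi$ has $2a+b\geq2$. So only the terms with $k\leq2\kappa-1$ contribute to the coefficient of $\eta^\kappa$.
\end{proof}

\subsection{The final test}

\begin{theorem}\label{thm:bounded}
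Given circuits for $f_1,\ldots,f_m$ and integers $h,N$ in binary, deciding whether $\Sol(h,N)\neq\varnothing$ belongs to $\CH$.
\end{theorem}

\begin{proof}
Take $d$ to be the largest formal degree of the circuits. Then $\delta$, $\kappa$ and $\prod_iq_i$ are at most $2^{\poly(L)}$, so a type has polynomial bit length.

Fix a type, with sample system $E$ of rank $B$. The polynomial $U_i(y)=\Nm_E(y-x_i)$ is monic of degree $B$ and vanishes at the $i$th coordinate of every solution. Given $l'=(l_1',\ldots,l_n')$ with $0\leq l_i'<B$, let $W_i$ be $\partial_y^{\,l_i'}U_i$, multiplied by a power of $t$ that clears negative exponents. Then $W=(W_1(x_1),\ldots,W_n(x_n))$ is a monic system over $\Q[t^{\pm1}]$.

Put $J_i=\partial_yW_i$. For an integer $v\geq0$, define
\begin{align*}
\Lambda_0&=\prod_{i=1}^nJ_i(x_i)^{2\kappa-1},
&\Lambda_i&=C_{W_i}(x_i)\prod_{i'\neq i}J_{i'}(x_{i'})^{2\kappa-1}\quad(1\leq i\leq n),\\
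\Lambda_s&=t^v,
&\Lambda_{n+j}&=\Lambda_0\varphi_j\quad(1\leq j\leq m).
\end{align*}
Recall that $s=n+m+1$. With new variables $T_0,\ldots,T_s$, let
\[
\Pi=\Nm_W\Bigl(\sum_{k=0}^sT_k\Lambda_k\Bigr)=\prod_{z}\ \sum_{k=0}^sT_k\Lambda_k(z).
\]
The product runs over the solutions $z\in\overline K^n$ of $W$, with multiplicity. No factor vanishes, since $\Lambda_s\neq0$. We claim that
\begin{equation}\label{eq:test}
S\neq\varnothing\iff
T_0\text{ occurs in }\TC_t\Pi\text{ for some type, some }l',\text{ and some }v\leq2^{\poly(L)}.
\end{equation}

Trailing coefficients are multiplicative. So $T_0$ occurs in $\TC_t\Pi$ exactly when some solution $z$ satisfies
\begin{equation}\label{eq:ineq}
\val\Lambda_0(z)\leq\val\Lambda_k(z)\qquad(1\leq k\leq s).
\end{equation}
The inequality for $k=s$ forces $\Lambda_0(z)\neq0$, so each $z_i$ is a simple root of $W_i$. By Lemma~\ref{lem:lagrange}, the other inequalities say that $z$ is good. Lemma~\ref{lem:good} then gives $S\neq\varnothing$.

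Conversely, let $z\in S$ be a point given by Theorem~\ref{thm:sample}. Choose $l_i'$ to be one less than the multiplicity of $z_i$ as a root of $U_i$. Then $z_i$ is a simple root of $W_i$, and~\eqref{eq:ineq} holds as soon as $v\geq\val\Lambda_0(z)$. The value $\Lambda_0(z)$ is a nonzero root of $\Nm_W(y-\Lambda_0)$. By Lemma~\ref{lem:norm}, the exponents of $t$ in this polynomial are bounded by $2^{\poly(L)}$. Its Newton polygon gives $\val\Lambda_0(z)\leq2^{\poly(L)}$. This proves~\eqref{eq:test}.

Finally, consider the chain of constructions
\[
g\ \longrightarrow\ (P_k)\ \longrightarrow\ (E_i)\ \longrightarrow\ (U_i)\ \longrightarrow\ (W_i)\ \longrightarrow\ (\Lambda_k)\ \longrightarrow\ \Pi.
\]
Each arrow consists of a constant number of operations that preserve explicitness, applied uniformly to a whole family. So $\Pi$ is explicit as a family indexed by the type, $l'$ and $v$. The condition on $\TC_t\Pi$ says that some monomial divisible by $T_0$ has a nonzero coefficient, while all monomials with a smaller exponent of $t$ have coefficient zero. Thus~\eqref{eq:test} uses a fixed number of quantifiers, over strings of polynomial length, in front of a $\CH$ predicate.
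\end{proof}

\section{Exact equations in the Counting Hierarchy}

It remains to bound the pole order and the precision needed for exact equations. Call a number \emph{small} if its absolute value is at most $2^{\poly(L)}$. In this section $L$ is the size of the circuits for $f_1,\ldots,f_m$ alone, so the bound does not depend on $h$ or $N$.

\subsection{Varying the exponents}

Fix the entries $(l_i,a_i)$ of a type, and put $w=(1,h,N,r_1,\ldots,r_n)$. Repeat the constructions of $\varphi_j$, $g$, $P_k$ and $E_i$ with independent variables $\tau=(\tau_0,\ldots,\tau_{n+2})$ in place of $t,t^h,t^N,t^{r_1},\ldots,t^{r_n}$. This gives polynomials $\widehat\varphi_j$ and a monic system $\widehat E$ over $\Q[\tau^{\pm1}]$. They have small exponents, and $\widehat E$ has small rank $B$. Substituting $\tau=t^w$ recovers $\varphi_j$ and $E$.

Let $\mathcal F=\{x_1,\ldots,x_n,\widehat\varphi_1,\ldots,\widehat\varphi_m\}$. Call $w\in\Z^{n+3}$ \emph{feasible} if $\widehat E(t^w,x)=0$ has a solution $z\in K^n$ with $\val\psi(t^w,z)\geq0$ for all $\psi\in\mathcal F$. By Theorem~\ref{thm:sample}, $\Sol(h,N)$ is nonempty exactly when some vector $(1,h,N,r)$ is feasible for some choice of $(l_i,a_i)$.

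\begin{lemma}\label{lem:cone}
Let $w$ be feasible. There are a small integer $e\geq1$ and a cone $\mathcal C\ni w$ such that every integer vector $w'\in\mathcal C$ with $w'\equiv w\pmod e$ is feasible. The cone is defined by strict or weak linear inequalities with small integer coefficients.
\end{lemma}

\begin{proof}
For $\psi\in\mathcal F\cup\{1\}$, form the matrix $\bigl(\Tr_{\widehat E}(\psi\,x^\alpha x^{\alpha'})\bigr)$, indexed by the monomial basis. At a point $\tau\in(\C^\times)^{n+3}$, this is Hermite's trace form. Its rank is the number of distinct solutions of $\widehat E$ at which $\psi\neq0$. List all minors of these matrices and all coefficients of the polynomials $\Nm_{\widehat E}(y-\psi)$. The entries of this finite list are Laurent polynomials in $\tau$, with exponents bounded by a small number $b_0$.

\emph{A domain with abelian fundamental group.}
Let $\mathcal C_0$ consist of the real vectors $w'$ for which $\langle\mu,w'\rangle$ and $\langle\mu,w\rangle$ have the same sign ($+$, $-$ or $0$) for every integer vector $\mu$ with $\|\mu\|_\infty\leq2b_0$. This cone is open in its linear span $V$. Let $\mathcal L=V\cap\Z^{n+3}$, and let $\mathbb T\subseteq(\C^\times)^{n+3}$ be the subtorus with cocharacter lattice $\mathcal L$.

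Two monomials from our list that have equal $w$-weight agree on $\mathbb T$. Hence each listed polynomial either vanishes on $\mathbb T$, or restricts to a polynomial with a unique term of least $w'$-weight. This term is the same for all $w'\in\mathcal C_0$. Let $\Omega\subseteq\mathbb T$ be the set on which, in every nonzero restriction, the absolute value of this term exceeds the sum of the absolute values of the other terms.

The set $\Omega$ is the preimage of an open convex subset of $V$ under $\tau\mapsto\log|\tau|$. For each $w'\in\mathcal C_0\cap\mathcal L$, it contains $t^{w'}$ for all $t\neq0$ sufficiently close to $0$. Therefore $\pi_1(\Omega)=\mathcal L$, and the loop traced by $t^{w'}$ as $t$ circles the origin represents $w'$.

\emph{Lifting loops.}
All the ranks above are constant on $\Omega$. The solutions of a monic system vary continuously, and here their number is constant. So they form an unramified covering of $\Omega$. The number of solutions with $\psi\neq0$ is constant too. Hence, on each connected component of the covering, each $\psi\in\mathcal F$ vanishes everywhere or nowhere.

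The solution $z$ that makes $w$ feasible is algebraic over $\C(t)$, and therefore convergent. It lifts the loop $w$ to a closed loop in some component $X$. So $\mathcal L'=\pi_1(X)$ is a subgroup of $\mathcal L$ that contains $w$ and has index $e\leq B$. For every $w'\in\mathcal C_0\cap\mathcal L'$, the map $t\mapsto t^{w'}$ on a punctured disc also lifts to $X$. The lift is a single-valued branch of an algebraic function. It is thus a solution $z'\in K^n$ of $\widehat E(t^{w'},x)=0$.

\emph{Valuations.}
Let $\psi\in\mathcal F$ be nonzero on $X$. Then $\val\psi(t^{w'},z')$ is the winding number of $\psi$ along the lifted loop. It therefore equals $\lambda_\psi(w')$ for a homomorphism $\lambda_\psi:\mathcal L'\to\Z$. The value of $\psi$ is a nonzero root of $\Nm_{\widehat E}(y-\psi)$, so two nonzero terms of this polynomial have equal valuation there. It follows that
\[
\lambda_\psi(w')=\langle\mu,w'\rangle/k
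\quad\text{for some integral }\mu,k\text{ with }\|\mu\|_\infty\leq2b_0,\ 1\leq k\leq B.
\]
There are finitely many pairs $(\mu,k)$, and finitely many proper subspaces of $V$ cannot cover $\mathcal C_0\cap\mathcal L'$. So one pair $(\mu_\psi,k_\psi)$ works on all of $\mathcal L'$.

Define $\mathcal C$ inside $\mathcal C_0$ by the inequalities $\langle\mu_\psi,w'\rangle\geq0$. Then $w\in\mathcal C$, and every vector of $\mathcal C\cap\mathcal L'$ is feasible. Finally, if $w'\in\mathcal C$ is congruent to $w$ modulo $e$, then $w'-w\in e\mathcal L\subseteq\mathcal L'$.
\end{proof}

\begin{proposition}\label{prop:exact}
There is an integer $b=2^{\poly(L)}$, depending only on $L$, with the following properties.
\begin{enumerate}
\item The $f_j$ have a common zero in $K^n$ if and only if $\Sol(b,\,b^2+b+1)\neq\varnothing$.
\item If $\Sol(h,1)\neq\varnothing$ for some $h$, then $\Sol(2b,1)\neq\varnothing$.
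\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal A=\{(h,N)\in\Z_{\geq0}^2:\Sol(h,N)\neq\varnothing\}$. Given $(h,N)\in\mathcal A$, take a feasible $w=(1,h,N,r)$ and apply Lemma~\ref{lem:cone}. Write $w'=(w\bmod e)+ey$. Require that $w'\in\mathcal C$, that its first entry is $1$, and that its next two entries are nonnegative. For integer $y$, these conditions form a system of weak linear inequalities in $n+3$ unknowns, with small coefficients.

Every integer solution of such a system is a small integer solution plus a nonnegative integer combination of small integer solutions of the homogeneous system~\cite[Sections~16.2 and~17.1]{Sch86}. Here the entries are bounded by $n+4$ times the largest absolute value of a minor of the augmented matrix. Projecting to the two coordinates of interest gives
\begin{equation}\label{eq:linear}
(h,N)\in(h_0,N_0)+\sum_{k\geq1}\Z_{\geq0}\,(h_k,N_k)\subseteq\mathcal A,
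\end{equation}
where the sum is finite and all $h_k,N_k$, including $h_0,N_0$, lie in $[0,b]$ for a small $b$. They are nonnegative because $\mathcal A\subseteq\Z_{\geq0}^2$.

Suppose that $N>b(h+1)$. Then some $k\geq1$ has $h_k=0$ and $N_k>0$, since otherwise~\eqref{eq:linear} would give $N\leq b+bh$. So $\Sol(h_0,N')$ is nonempty for every $N'$. By Greenberg's theorem~\cite{Gre66}, a polynomial system over $\OO$ that is solvable modulo every power of $t$ is solvable in $\OO$. Apply this to the polynomials $t^{h_0d}f_j(t,t^{-h_0}x)$. We obtain a common zero of the $f_j$ of order at most $h_0\leq b$.

Taking $(h,N)=(b,b^2+b+1)$ proves one direction of (i). For the other, a common zero of any order $h$ puts $(h,N)$ in $\mathcal A$ for every $N$. The preceding paragraph then gives a common zero of order at most $b$.

For (ii), apply~\eqref{eq:linear} with $N=1$. Either $N_0=1$, or $N_0=0$ and adding a single vector $(h_k,N_k)$ makes the second coordinate $1$. In both cases the first coordinate is at most $2b$.
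\end{proof}

\subsection{From sentences to equations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:exact}(i) and Theorem~\ref{thm:bounded}, solvability of a system of equations in $K$ is in $\CH$. We reduce Problem~\ref{prob:ex} to this case in polynomial time.

Clear rational denominators gate by gate, and push all negations to the atoms. An element $y\in K$ lies in $\OO$ exactly when $1+ty^2$ is a square in $K$; this classical fact follows from Hensel's lemma and the parity of the valuation. Hence each literal can be expressed by equations in fresh variables:
\begin{align*}
f\neq0&\iff\exists y\ \ fy=1,\\
\val f\geq\val f'&\iff\exists y,z\ \ (f=yf'\ \wedge\ z^2=1+ty^2),\\
\val f<\val f'&\iff f\neq0\ \wedge\ \val f'\geq\val(tf).
\end{align*}

Introduce a variable $c_\phi$ for each subformula $\phi$. For a literal $\phi$, multiply its equations by $c_\phi$. For the connectives, impose $c_{\phi\wedge\phi'}=c_\phi c_{\phi'}$ and $c_{\phi\vee\phi'}=c_\phi+c_{\phi'}$. Finally require $c_\Phi y=1$ for a fresh variable $y$.

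In any solution, $c_\phi\neq0$ implies that $\phi$ holds. Conversely, if $\Phi(x)$ holds, assign $1$ to the true literals and $0$ to the others. Then $c_\Phi$ is a positive integer, and the system has a solution.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
APS of order $h$ asks whether $\Sol(h,1)\neq\varnothing$. By Proposition~\ref{prop:exact}(ii), binary search in $[0,2b]$ finds the least order or shows that there is no approximate solution. This proves (i).

For (ii), we may assume that $r$ is at most the number of entries of $T$. The entries of the vectors are then polynomially many unknowns, and the question is whether $\Sol(0,h+1)\neq\varnothing$ for the resulting equations. The answer is monotone in $h$. If some $h$ works, then the system expressing $T$ as a sum of $r$ simple tensors has an approximate solution. It has one of order at most $2b$, so $h=6b$ works, and binary search applies.

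For (iii), solvability modulo $t^N$ means $\Sol(0,N)\neq\varnothing$. The other two problems are instances of Problem~\ref{prob:ex}.
\end{proof}

\section{Conclusion and open questions}

In characteristic zero, the Counting Hierarchy bound for APS extends to every existential question about Laurent series. In particular, it covers the optimal order of an approximation. We have not lowered the level of the hierarchy for APS itself. Whether APS lies in the polynomial hierarchy, as asked in~\cite{AHPS26}, remains open.

\paragraph{An algebraic proof of persistence.}
Proposition~\ref{prop:move} is an algebraic statement, but its proof relies on Floer cohomology through Theorem~\ref{thm:mclean}. Can it be proved by algebraic means?

\paragraph{Other valued fields.}
Does the same bound hold for the existential theories of $\mathbb R((t))$ and $\Q_p$? Our proof uses complex geometry, and it uses the connectedness of the set where $p(u)\neq0$. Both would need substitutes.

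\end{document}
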